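# Almost everywhere global existence for the spatial five-body problem and for planar point vortices with arbitrary circulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all positive masses, Lebesgue-almost every initial condition of the Newtonian five-body problem in $\mathbb R^3$ has a solution defined for all time. This settles the first open case of the first problem on Simon's 1984 list. We also prove that almost every initial configuration of planar Euler point vortices has a global solution, for any number of vortices and any nonzero circulations. This removes the non-neutrality hypothesis of Marchioro and Pulvirenti.

## 1. Introduction

### 1.1 Five bodies

Let $m_i>0$ and $\kappa_{ij}\in\mathbb R$. Consider the Hamiltonian

$$H=\sum_{i=1}^N\frac{|p_i|^2}{2m_i}-\sum_{i<j}\frac{\kappa_{ij}}{|q_i-q_j|},\qquad q_i,p_i\in\mathbb R^3, \tag{1}$$

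on the set where the $q_i$ are distinct. Newtonian gravity is the case $\kappa_{ij}=m_im_j$. Simon's first problem [Si] asks whether almost every gravitational solution is global.

The best previous results are these.

- Collision singularities have measure zero for every $N$ (Saari [S1]; Fleischer and Knauf [FK] for more general potentials).
- Non-collision singularities, in which particles escape to infinity in finite time, exist for five bodies in $\mathbb R^3$ (Xia [X]).
- Non-collision singularities have measure zero for $N=4$ (Saari [S2], 1977).
- For larger $N$, Quaschner [Q] proved that those singularities have measure zero in which every unbounded subsystem has exactly four particles, under a condition on asymptotic directions. That paper, of September 2026, records that the full question has been answered only up to $N=4$.

**Theorem 1.** *Let $N=5$. For all $m_i>0$ and all $\kappa_{ij}\in\mathbb R$, Lebesgue-almost every initial condition for (1) has a collision-free solution defined for all $t\in\mathbb R$.*

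### 1.2 Point vortices

Let $\gamma_i\in\mathbb R\setminus\{0\}$, and consider

$$\dot z_i=\frac1{2\pi}\sum_{j\ne i}\gamma_j\frac{(z_i-z_j)^\perp}{|z_i-z_j|^2},\qquad z_1,\dots,z_N\in\mathbb R^2. \tag{2}$$

Almost everywhere global existence is known on the torus [DP] and in smooth bounded domains [Do]. In the plane, Marchioro and Pulvirenti [MP2, Ch. 4] proved it assuming $\sum_{i\in S}\gamma_i\neq0$ for every nonempty $S$. Godard-Cadillac [G, Theorem 2.7] needed this only for proper subsets, and conjectured that no hypothesis is needed [G, Conjecture 2.6]. Both results exclude, for example, any system of three or more vortices that contains the circulations $+1$ and $-1$.

**Theorem 2.** *For every $N$ and all nonzero $\gamma_1,\dots,\gamma_N$, Lebesgue-almost every initial condition for (2) has a collision-free solution defined for all $t\in\mathbb R$.*

We make no claim about six or more bodies, the planar five-body problem, or vortex kernels more singular than Euler's.

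### 1.3 Method

We start from the approach of Geldhauser and Romito [GR, Theorem 3.1 and Proposition 3.8], who follow [MP1, MP2]. The singular interactions inside a cluster cancel when the cluster is tested against a smooth function. This is the symmetrisation of Delort and Schochet [De, Sc], and it localises the motion. Once the motion is confined, Liouville's theorem shows that singularities are improbable.

In our two problems the cancellation does not confine the motion to a bounded set. We use it instead to force singular orbits into unbounded sets of small volume. Counting phase-space volume along singular orbits is also the principle behind [S1, S2, FK]. The proofs below use none of the theorems quoted above.

## 2. The Liouville inequality

Both systems are smooth, divergence-free and reversible, so it suffices to treat positive times. Let $\phi_t$ be the flow and $T^+(\zeta)$ the forward lifetime of $\zeta$. Fix a compact set $\mathcal K$ of collision-free initial data and a time $T\ge1$. We must show that $\{\zeta\in\mathcal K:T^+(\zeta)\le T\}$ is null.

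Constants $C,c>0$ may depend on the system, $\mathcal K$ and $T$, but not on the orbit. We write $|B|$ for the Lebesgue measure of a set $B$.

Each $\phi_t$ is injective and preserves volume on its domain. Hence, for Borel $f\ge0$,

$$\int_{\mathcal K}\int_0^{\min(T,T^+(\zeta))}f(\phi_t\zeta)\,dt\,d\zeta\le T\int f. \tag{3}$$

Taking $f=\sum_k\theta_k^{-1}\mathbf 1_{B_k}$ gives the following principle.

**(BC)** *If $\sum_k|B_k|/\theta_k<\infty$, then almost every orbit from $\mathcal K$ spends, before time $T$, a time less than $\theta_k$ in $B_k$ for all large $k$.*

## 3. Five bodies: four lemmas

By Galilean invariance we work in the space $\sum m_iq_i=\sum p_i=0$. The energy $H$ and angular momentum $L$ are conserved, so $|H|,|L|\le E$ on all orbits from $\mathcal K$, for some $E$. **Every set of states below is understood to include these two constraints.**

### 3.1 Notation

Start with five singleton clusters. At step $j=1,\dots,4$, merge two clusters whose distance as sets is smallest, and call that distance $r_j$. Ties may be broken arbitrarily, and sets of states defined through this procedure are unions over the possible choices.

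Equivalently, $r_j$ is the least $r$ for which the graph joining particles at distance at most $r$ has at most $5-j$ components. Thus $r_1\le\dots\le r_4$ are Lipschitz functions of $q$. The numbers $r_1,r_2$ are the two smallest of the ten mutual distances.

We use the following terms.

- The *binary* is the pair merged at step 1.
- The *reduced bodies* are the four clusters present after step 1. They have masses $M_a$, barycentres $Q_a$ and velocities $v_a$. Put $Q_{ab}=Q_a-Q_b$, $v_{ab}=v_a-v_b$ and $\nu=\max_a|v_a|$.
- The *near pair* is the pair of reduced bodies merged at step 2. The other five pairs of reduced bodies are *far*.
- The *groups* are the three clusters present after step 2.

Let $M=\sum m_i$. For a nonempty proper subset $S$ of the particles, put

$$p_S=\sum_{i\in S}p_i,\qquad d_S=\min_{i\in S,\ j\notin S}|q_i-q_j|.$$

The energy bound gives a constant $C_0$ such that

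$$|p_S|^2\le C_0(1+1/r_1)\quad\text{for all }S. \tag{4}$$

The force inside the binary cancels from the equation for its barycentre. So, as long as the binary's length is at most $\frac12\min|Q_{ab}|$,

$$M_a\dot v_a=\sum_{b\neq a}F_{ab},\qquad F_{ab}=-F_{ba},\qquad |F_{ab}|\le C|Q_{ab}|^{-2}. \tag{5}$$

### 3.2 Control of velocities

The first lemma is an analogue, in velocity space, of the uniform displacement bound for vortices in [MP2, GR].

**Lemma 3.** *Suppose that (5) holds and $\min|Q_{ab}|\ge\ell$ on a time interval $I$. Then each $v_a$ varies by at most $C\ell^{-1/2}$ on $I$, whatever the length of $I$.*

*Proof.* Rescaling length by $\ell$ and time by $\ell^{3/2}$, assume $\ell=1$. Put $b_j=B\cdot100^{5-j}$ for $1\le j\le5$, where $B$ is a large constant.

Let $j\le4$ be the largest integer such that, at some time $t_0\in I$, some $j$ of the velocities are pairwise at least $b_j$ apart. The value $j=1$ always qualifies. Call these $j$ bodies leaders. Let $I'\subset I$ be the maximal interval containing $t_0$ on which $|v_a(t)-v_a(t_0)|\le b_j/10$ for all $a$.

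On $I'$ the leaders' velocities are at least $0.8\,b_j$ apart. By maximality of $j$, every velocity is within $b_{j+1}$ of that of a leader. This leader is unique and, by continuity, constant on $I'$. This divides the bodies into $j$ classes.

Let $a,b$ belong to different classes. On $I'$, the component of $Q_{ab}$ along $v_{ab}(t_0)$ increases at rate at least $b_j/2$. Since also $|Q_{ab}|\ge1$,

$$\int_{I'}|Q_{ab}|^{-2}dt\le\frac2{b_j}\int_{\mathbb R}\min(1,x^{-2})\,dx=\frac8{b_j}.$$

Forces within a class cancel. So the barycentric velocity of each class changes by at most $C/b_j$, which is at most $b_{j+1}$ if $B$ is large.

Each velocity is within $2b_{j+1}$ of the barycentric velocity of its class. Hence $|v_a(t)-v_a(t_0)|\le5b_{j+1}=b_j/20$ on $I'$. By continuity $I'=I$. ∎

**Lemma 4 (free flight).** *There is a constant $C_1$ with the following property. Let $I\subset[0,T^+)$ be an interval and $s\in I$. Define the reduced bodies on $I$ using the binary at time $s$. Assume $\nu_0:=\nu(s)\ge C_1$ and $0<\eta\le\nu_0/2$.*

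*For each pair $a\ne b$, let $X_{ab}(t)$ be either $Q_{ab}(t)$ or the tangent line $Q_{ab}(s)+(t-s)v_{ab}(s)$. In the second case assume $|X_{ab}(t)|\ge4\eta|t-s|$ on $I$. Suppose that, for all pairs,*

$$\inf_I|X_{ab}|\ge C_1\nu_0^{-2},\qquad\int_I|X_{ab}|^{-2}dt\le\eta/C_1.$$

*Then, throughout $I$, the binary is the unique closest pair and $|v_a(t)-v_a(s)|\le\eta$ for all $a$.*

*Proof.* Consider the maximal subinterval containing $s$ on which the velocity bounds hold. There $|Q_{ab}|\ge|X_{ab}|/2$. Also some $|v_a|\ge\nu_0/2$. If $C_1$ is large, (4) therefore gives

$$r_1\le C\nu_0^{-2}\le\tfrac14\min|Q_{ab}|.$$

So whenever the original binary is a closest pair, it is the unique one. By continuity it remains so, and (5) applies. It follows that

$$|v_a(t)-v_a(s)|\le C\sum_b\int_I|X_{ab}|^{-2}dt\le\eta/2$$

if $C_1$ is large. Hence the subinterval is all of $I$. ∎

We will use the following fact. On a half-line of times $t$ where $(t-s)\,x\cdot u\ge0$,

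$$|x+(t-s)u|\ge\max(|x|,|u||t-s|),\qquad\int\frac{dt}{|x+(t-s)u|^2}\le\frac2{|x||u|}. \tag{6}$$

### 3.3 A coarse speed, and localisation

Fix $\Lambda=2C_0+64M^2C_1$. Define a continuous function $w\ge0$ on phase space by

$$w^2=\max_S\big(|p_S|^2-\Lambda/d_S\big)_+.$$

It disregards the fast internal motion of a tight binary. By definition,

$$|p_S|\le w+\sqrt{\Lambda/d_S}\quad\text{for all }S. \tag{7}$$

Suppose $w^2\ge2C_0$, and let $S$ attain the maximum. Then (4) gives $\Lambda/d_S\le C_0/r_1$. So $S$ does not split the binary, and

$$d_S\ge2r_1,\qquad w\le|p_S|\le M\nu,\qquad r_1\le2C_0/w^2. \tag{8}$$

**Lemma 5 (localisation).** *If $w\le V$ on $[s,t]$, then $|q_i(t)-q_i(s)|\le C\big(V(t-s)+V^{-2}\big)$ for every $i$.*

*Proof.* At a given time, take a minimal spanning tree of the five positions. Deleting an edge $e=\{j,k\}$ leaves a component $S_e$ containing $j$. By minimality, $d_{S_e}=|q_j-q_k|$. Since the total momentum is zero, summation by parts along the tree gives the symmetrised identity

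$$\frac d{dt}\sum_jm_j\varphi(q_j)=\sum_{e=\{j,k\}}p_{S_e}\cdot\big(\nabla\varphi(q_j)-\nabla\varphi(q_k)\big).$$

Suppose $|\nabla\varphi|\le C/\ell$ and $|D^2\varphi|\le C/\ell^2$, with $\ell\ge V^{-2}$. By (7), an edge of length $r$ contributes at most

$$C(V+r^{-1/2})\min(r/\ell^2,1/\ell)\le CV/\ell.$$

Take $\ell=V^{-2}+BV(t-s)$ with $B$ large. At time $s$, one of the five shells $n\ell<|x-q_i(s)|<(n+1)\ell$, $1\le n\le5$, contains no particle. Choose $\varphi\ge0$ as above, supported in that shell and equal to $1$ on its middle sphere.

The sum $\sum m_j\varphi(q_j)$ starts at zero and stays below $C/B<m_i$ on $[s,t]$. So particle $i$ never reaches that sphere, and it moves by at most $6\ell$. ∎

In particular, if $V\ge1$ and $w\le V$ on $[0,t]$ with $t\le T$, then $|q|\le CV$ on $[0,t]$.

### 3.4 Volumes

Suppose step $j$ merges the clusters $A$ and $B$. Let $x_j$ be the difference of their barycentres, and put $y_j=\mu_j\dot x_j$, where $\mu_j=m_Am_B/(m_A+m_B)$. These are Jacobi coordinates, and there are finitely many such systems.

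In each system, Lebesgue measure is a constant multiple of $\prod dx_j\,dy_j$. The kinetic energy is $\sum|y_j|^2/(2\mu_j)$, and $L=\sum x_j\times y_j$. Since $d_A=d_B=r_j$, (7) gives

$$|x_1|=r_1,\qquad|x_j|\le4r_j,\qquad|y_j|\le C(w+|x_j|^{-1/2}). \tag{9}$$

Fix all coordinates except $y_1$. The constraint $|H|\le E$ confines $|y_1|^2$ to an interval of length $C$, and gives $|y_1|^2\le C(1+1/|x_1|)$. Hence

$$\text{the admissible }y_1\text{ have volume at most }C(1+|x_1|^{-1/2}). \tag{10}$$

For $V\ge1$ and $\rho\ge V^{-2}$, put

$$\mathcal D(\rho)=\{(x,y)\in\mathbb R^6:|x|\le\rho,\ |y|\le C(V+|x|^{-1/2})\}.$$

Direct integration gives $|\mathcal D(\rho)|\le C(\rho V)^3$. For $J\in\mathbb R^3$ and $h>0$ we also have

$$\big|\{(x,y)\in\mathcal D(\rho):|x\times y+J|\le h\}\big|\le C\rho Vh^2\min(1,h/|J|). \tag{11}$$

Indeed, for fixed $x$ the vector $y$ lies in a cylinder of radius $h/|x|$ and length $C(V+|x|^{-1/2})$. Moreover $|J\cdot x|\le h|x|$, which restricts $x/|x|$ to a fraction $\min(1,h/|J|)$ of the sphere. Integration in polar coordinates gives (11).

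**Lemma 6.** *Let $Z$ be a set of states on which, in a fixed Jacobi system,*

$$|x_1|=r_1\le CV^{-2},\qquad(x_2,y_2)\in D_2,\qquad|x_2\times y_2|\le C,$$

$$(x_3,y_3)\in D_3\subset\mathcal D(\rho),\qquad(x_4,y_4)\in\mathcal D(CV).$$

*The set $D_3$ may depend on $(x_2,y_2)$, provided $|D_3|\le\beta$. Then*

$$|Z|\le CV^{-3}|D_2|\,(\rho V\beta)^{1/2}.$$

*Proof.* The energy bound gives $|x_1\times y_1|\le C$. So $|L|\le E$ implies $|x_3\times y_3+x_4\times y_4|\le C$.

By (10), integration over $(x_1,y_1)$ contributes at most $CV^{-5}$. By (11), integration over $(x_4,y_4)$ contributes at most $CV^2/|x_3\times y_3|$. Finally, (11) with $J=0$ gives, for every $h>0$,

$$\int_{D_3}\frac{dx\,dy}{|x\times y|}\le C\rho Vh+\frac\beta h.$$

Choose $h=(\beta/(\rho V))^{1/2}$ and integrate over $D_2$. ∎

## 4. Proof of Theorem 1

Consider the orbits from $\mathcal K$ with $T^+\le T$. We first dispose of those on which $w$ is bounded. On the others, growth of $w$ requires very close encounters. Next to such an encounter the four reduced bodies must avoid flying apart freely, and we show that this confines the state to a small set.

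### Step 0. Orbits with bounded $w$

Suppose $w\le V$ on $[0,T^+)$ for an integer $V\geq 1$. By Lemma 5 the orbit stays in $\{w\le V,\ |q|\le CV\}$. On this set, (4) gives

$$\Big|\frac d{dt}\log|q_i-q_j|\Big|\le C_V\,r_1^{-3/2}.$$

By (9) and (10), the integral of $r_1^{-3/2}$ over this set is at most

$$C_V\int_{|x_1|\le CV}|x_1|^{-2}dx_1<\infty.$$

By (3), along almost every such orbit the mutual distances stay bounded below. Positions and momenta are then bounded too, so the solution extends past $T^+$, a contradiction. Thus these orbits form a null set.

From now on $w$ is unbounded. Let $V_k=\lambda^k$, where $\lambda\ge2$ is fixed in Step 1. For large $k$, let $t_k$ be the first time at which $w=V_k$. Then $t_k\uparrow T^+$. When $k$ is fixed we write $V=V_k$.

### Step 1. Every increase of scale requires a close encounter

*If $\lambda$ is large enough, then for every large $k$ there is $s_k\in[t_{k-1},t_k]$ with*

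$$w(s_k)\ge V/\lambda,\qquad r_2(s_k)\le8C_0\lambda^2V^{-2}. \tag{12}$$

Let $s$ be the last time before $t_k$ at which $w=V/\lambda$. Suppose that $r_2>8C_0\lambda^2V^{-2}$ throughout $[s,t_k]$.

By (8), $r_1<r_2/4$ on this interval. So the binary does not change, $\min|Q_{ab}|\ge\frac34r_2$, and (5) holds. By (7), $\nu(s)\le CV/\lambda$. By Lemma 3, $\nu(t_k)\le CV/\lambda$ as well. Then (8) gives

$$V=w(t_k)\le CV/\lambda,$$

with $C$ independent of $\lambda$. Fixing $\lambda>C$ gives a contradiction. Constants may now depend on $\lambda$.

### Step 2. Almost surely, the groups are far apart at these encounters

Put

$$A_V=\{w\le V,\ |q|\le CV,\ r_2\le CV^{-2},\ r_3\le2V^{2/5}\}.$$

By (9), Lemma 6 applies with $D_2=\mathcal D(CV^{-2})$, $\rho=CV^{2/5}$ and $D_3=\mathcal D(\rho)$. It gives

$$|A_V|\le CV^{-3}\cdot V^{-3}\cdot V^{14/5}=CV^{-3}V^{-1/5}.$$

If $r_3(s_k)\le V^{2/5}$, Lemma 5 shows that the orbit lies in $A_V$ throughout $[s_k-V^{-3},s_k]$. By (BC), after discarding a null set we may assume

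$$r_3(s_k)>V_k^{2/5}\quad\text{for all large }k. \tag{13}$$

It follows that

$$t_{k+1}-t_k\ge V_k^{-2/3}\quad\text{for infinitely many }k. \tag{14}$$

Otherwise, applying Lemma 5 on each $[t_j,t_{j+1}]$ and summing would give $|q(s_k)|=O(V_k^{1/3})$, contrary to (13).

Fix a large $k$ satisfying (14), and put

$$\theta=V^{-2/3},\qquad W=[s_k-\theta,s_k+\theta]\subset[0,t_{k+1}].$$

On $W$ we have $w\le\lambda V$ and $|q|\le CV$, and each particle moves by at most $CV^{1/3}$. Therefore the three groups do not change on $W$. Their diameters are at most $CV^{1/3}$, and their mutual distances are at least $\frac12V^{2/5}$. In particular, their total momenta vary by at most $1$ on $W$.

The vector $J=x_1\times y_1+x_2\times y_2$ is the sum of the angular momenta of the groups about their own barycentres. By (9) and (12), $|J(s_k)|\le C/V$. Internal torques cancel, so $|\dot J|\le CV^{1/3}V^{-4/5}$. Hence

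$$|J|\le C/V+CV^{-17/15}\le C/V\quad\text{on }W. \tag{15}$$

### Step 3. The binary stays tight on one half of $W$

*On at least one of the intervals $[s_k-\theta,s_k]$ and $[s_k,s_k+\theta]$, which we call $W'$, we have $\nu\ge cV$.*

At time $s_k$, let $S$ attain the maximum defining $w$. Then $|p_S|\ge V/\lambda$ and $|p_S|^2\ge\Lambda/d_S$. By (8), $S$ is a union of reduced bodies. Let $P$ be the largest norm of the three group momenta at time $s_k$.

If $P\ge|p_S|/6$, then some group has momentum at least $cV$ throughout $W$. This proves the claim in that case.

Suppose $P<|p_S|/6$. Then $S$ is not a union of groups, so it separates the near pair. The momentum of either member of that pair is a fraction of their group's momentum, plus or minus $y_2$. Thus $|p_S|\le3P+|y_2|$, and so $|y_2|\ge|p_S|/2$.

Also $r_2=d_S\ge2r_1$, so $|x_2|\ge r_2-r_1\ge r_2/2$. With $u=|\dot x_2(s_k)|$ we obtain, at time $s_k$,

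$$u\ge cV,\qquad\nu\ge u/2,\qquad|x_2|u^2\ge\frac\Lambda{8M^2}\ge8C_1.$$

Let $W'$ be a half of $W$ on which $(t-s_k)\,x_2(s_k)\cdot\dot x_2(s_k)\ge0$. Apply Lemma 4 on $W'$ with $\eta=u/4$. For the near pair use the tangent line; its hypotheses follow from (6) and the last display. For the far pairs use the true separations, which are at least $\frac14V^{2/5}$.

The lemma gives $\nu\ge u/4$ on $W'$, and the claim follows.

By the energy bound, on $W'$ we now have $r_1\le CV^{-2}$ and $|x_1\times y_1|\le Cr_1^{1/2}\le C/V$. Together with (15), this shows that during $W'$ the orbit lies in

$$G_V=\{w\le\lambda V,\ |q|\le CV,\ r_1\le CV^{-2},\ r_2\le CV^{1/3},\ r_3\ge1,\ |x_2\times y_2|\le C/V\}.$$

### Step 4. Two small sets

Define

$$B'_V=G_V\cap\{|x_2||y_2|\le V^{1/4}\},$$

$$B''_V=(G_V\setminus B'_V)\cap\{|Q_{ab}\times v_{ab}|\le V^{8/9}\text{ for some far pair}\}.$$

For $B'_V$, the cylinder argument used for (11) bounds the volume of the admissible $(x_2,y_2)$ by

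$$CV^{-2}\int_0^{CV^{1/3}}\min\big(V^{1/4}/r,\ V+r^{-1/2}\big)\,dr\le CV^{-7/4}\log V.$$

Lemma 6 with $\rho=CV$ and $\beta=CV^6$ gives

$$|B'_V|\le CV^{-3/4}\log V=C\theta V^{-1/12}\log V. \tag{16}$$

On $G_V\setminus B'_V$, (9) gives $V^{1/4}<CV|x_2|+CV^{1/6}$. For large $V$ we deduce, using (7) and $|x_2|\le CV^{1/3}$, that

$$|x_2|\ge cV^{-3/4},\qquad\nu\le CV,\qquad|\dot x_2|\ge cV^{-1/12}. \tag{17}$$

To estimate $|B''_V|$, fix the first two merges and the far pair $(a,b)$. Use the Jacobi system whose third merge joins the groups containing $a$ and $b$, whether or not these are the closest groups. All of $x_3,y_3,x_4,y_4$ have norm at most $CV$. Moreover, with a suitable orientation,

$$Q_{ab}=x_3+\alpha x_2,\qquad\mu_3v_{ab}=y_3+\alpha'y_2,$$

where $\alpha,\alpha'$ depend only on the masses and these discrete choices.

For fixed $(x_2,y_2)$, translate $(x_3,y_3)$ and apply (11) with $J=0$. The admissible $(x_3,y_3)$ have volume at most $\beta=CV^2V^{16/9}$. Also by (11), the admissible $(x_2,y_2)$ have volume at most $CV^{4/3}V^{-2}=C\theta$. Lemma 6 with $\rho=CV$ now gives

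$$|B''_V|\le CV^{-3}\,\theta\,V^{26/9}=C\theta V^{-1/9}. \tag{18}$$

### Step 5. The orbit lies in $B'_V\cup B''_V$ throughout $W'$

Suppose this fails at some $s\in W'$. Put $I=[s,T^+)$ if $x_2(s)\cdot\dot x_2(s)\ge0$, and $I=[0,s]$ otherwise. We check the hypotheses of Lemma 4 on $I$, with $\eta=V^{-1/8}$ and tangent lines for all pairs. Recall that $\nu(s)\ge cV$ and that $V$ is large.

For the near pair, (6), (17) and $|x_2||y_2|>V^{1/4}$ give

$$|X_{ab}(t)|\ge c\max\big(V^{-3/4},V^{-1/12}|t-s|\big),\qquad\int_I|X_{ab}|^{-2}dt\le CV^{-1/4}.$$

For a far pair, the distance from the tangent line to the origin is

$$\frac{|Q_{ab}\times v_{ab}|}{|v_{ab}|}\ge cV^{-1/9}\ge4\eta T,$$

and

$$\int_{\mathbb R}|X_{ab}|^{-2}dt=\frac\pi{|Q_{ab}\times v_{ab}|}\le\pi V^{-8/9}.$$

All the hypotheses therefore hold. On $I$ the binary remains the closest pair, and the reduced velocities differ from their values at $s$ by at most $\eta$.

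If $I=[s,T^+)$, then (8) shows that $w$ is bounded, a contradiction. If $I=[0,s]$, then $\nu(0)\ge cV-\eta$. This is impossible for large $V$, since $\mathcal K$ is compact.

### Conclusion

Apart from the null sets of Steps 0 and 2, every singular orbit spends a time at least $V_k^{-2/3}$ in $B'_{V_k}\cup B''_{V_k}$ for infinitely many $k$. By (16) and (18),

$$\sum_kV_k^{2/3}\,|B'_{V_k}\cup B''_{V_k}|<\infty,$$

where the sum runs over large $k$. By (BC), these orbits also form a null set. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Assume $N\ge2$, and identify $\mathbb R^2$ with $\mathbb C$. Choose $R_0$ with $|z_i|\le R_0$ on $\mathcal K$. Let $\Omega$ be the set of configurations reached from $\mathcal K$ at times $0\le t\le T$ with $t<T^+$. This set is $\sigma$-compact. Put

$$\Omega_R=\Omega\cap\{\max|z_i|\le R\},\qquad r_{ij}=|z_i-z_j|,\qquad r=\min_{i\ne j}r_{ij}.$$

We show that $|\Omega_R|$ grows only like a power of $\log R$. The reason is that a distant cluster must be neutral, and its dipole moment must be at most inversely proportional to its distance.

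Symmetrisation gives

$$\frac d{dt}\sum_i\gamma_i\varphi(z_i)=\frac1{2\pi}\sum_{i<j}\gamma_i\gamma_j\frac{(z_i-z_j)^\perp}{r_{ij}^2}\cdot\big(\nabla\varphi(z_i)-\nabla\varphi(z_j)\big).$$

So, if $\varphi$ vanishes on the disc of radius $R_0$,

$$\Big|\sum_i\gamma_i\varphi(z_i)\Big|\le C\|D^2\varphi\|_\infty\quad\text{for all }z\in\Omega. \tag{19}$$

Add an auxiliary point $z_0=0$ with $\gamma_0=0$. It is not counted in the definition of $r$. A *$d$-cluster* is a component of the graph on $\{0,\dots,N\}$ that joins points at distance at most $d$. Its diameter is at most $Nd$. For a set $S$ of indices, write $\Gamma_S=\sum_{i\in S}\gamma_i$ and $P_S=\sum_{i\in S}\gamma_iz_i$.

**Lemma 7.** *There is $D\ge1$ such that, for $z\in\Omega$ and $d\ge D$, every $d$-cluster $S$ not containing $0$ satisfies $\Gamma_S=0$ and $|P_S|\le C/d$.*

*Proof.* Choose a smooth $\chi$ equal to $1$ at the points of $S$ and supported within distance $d/2$ of them, with $|D^n\chi|\le Cd^{-n}$ for $n\le2$. If $D>2R_0$, then (19) gives $|\Gamma_S|\le C/d^2$. There are finitely many partial sums of the $\gamma_i$, so $\Gamma_S=0$ if $D$ is large.

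Now fix a point $\xi$ of the cluster and apply (19) to $\varphi(x)=(x-\xi)\chi(x)$. Here $\|D^2\varphi\|_\infty\le C/d$, and the sum in (19) equals $P_S$. ∎

**Lemma 8.** *For $R\ge2$ we have $|\Omega_R|\le C(\log R)^N$. For $1\le i<j\le N$ and $\varepsilon>0$,*

$$|\Omega_R\cap\{r_{ij}\le\varepsilon\}|\le C(\log R)^N\times\begin{cases}R^2\varepsilon^2&\text{always},\\ \varepsilon^2&\text{if }\gamma_i\gamma_j>0.\end{cases}$$

*Proof.* Given $z\in\Omega_R$, let $G_0,\dots,G_n$ be its $D$-clusters, with $0\in G_0$. Each $G_a$ with $a\ge1$ is neutral, so it has at least two members. Let $\xi_a$ be the position of the member of $G_a$ with least index.

For $a\ge1$, choose $b<a$ minimising $|\xi_a-\xi_b|$, and put $u_a=\xi_a-\xi_b$. Then $1\le|u_a|\le2R$.

Let $S_a$ be the $d$-cluster containing $G_a$, where $d=\max(D,|u_a|/(2N))$. Either $S_a=G_a$, or its diameter is at most $|u_a|/2$. In both cases $S_a$ is the union of $G_a$ and some of the $G_b$ with $b>a$. By Lemma 7,

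$$|P_{S_a}|\le C/|u_a|.$$

Consider the following $N$ complex linear forms in $(z_1,\dots,z_N)$:

- the forms $u_a$, for $1\le a\le n$;
- the forms $P_{S_a}$, for $1\le a\le n$;
- the forms $z_l-\xi_a$ for $l\in G_a$, omitting the two least indices of $G_a$ if $a\ge1$, and omitting $l=0$ if $a=0$.

They are coordinates on $\mathbb C^N$. Indeed, by triangularity they determine every $\xi_a$ and, for $a\ge1$, every $P_{G_a}=\sum_{l\in G_a}\gamma_l(z_l-\xi_a)$. Hence they determine every $z_l$. Only finitely many coordinate systems arise in this way.

Choose integers $k_a$ with $2^{k_a-1}<|u_a|\le2^{k_a}$. Then $z$ lies in a polydisc whose radii, for the three types of coordinate, are $2^{k_a}$, $C2^{-k_a}$ and $ND$. Each such polydisc has volume at most $C$, and at most $C(\log R)^N$ of them occur. This proves the first bound.

Expand $z_i-z_j$ in these coordinates. Suppose it has a nonzero coefficient on a coordinate of radius $\rho$. Integrating first in that coordinate shows that $\{r_{ij}\le\varepsilon\}$ occupies a fraction at most $C\varepsilon^2/\rho^2$ of the polydisc. All radii are at least $c/R$, which gives the general bound.

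The forms $P_{S_a}$ have the same span as $P_{G_1},\dots,P_{G_n}$. The form $z_i-z_j$ can lie in this span only if $\{i,j\}=G_a$ for some $a\ge1$, and this forces $\gamma_i+\gamma_j=0$. So if $\gamma_i\gamma_j>0$, we can use a coordinate with $\rho\ge1$. ∎

**Lemma 9.** *There is $\sigma\in(0,\frac12]$ such that, for large $R$, every $z\in\Omega$ with $r\le R^{-1/2}$ has a pair with $\gamma_i\gamma_j>0$ and $r_{ij}\le R^{-\sigma}$.*

*Proof.* Let $d_{ij}$ be the least $d\ge D$ for which $i$ and $j$ lie in the same $d$-cluster. Then $d_{ij}\le\max(D,r_{ij})\le Nd_{ij}$. Moreover,

$$\sum_{i<j}\gamma_i\gamma_j\log\frac{d_{ij}}D=\int_D^\infty\sum_{\{S,S'\}}\Gamma_S\Gamma_{S'}\,\frac{d\ell}\ell=0.$$

The inner sum runs over pairs of distinct $\ell$-clusters, and it vanishes by Lemma 7. Hence $\big|\sum_{i<j}\gamma_i\gamma_j\log_+r_{ij}\big|\le C$.

The energy $\sum_{i<j}\gamma_i\gamma_j\log r_{ij}$ is conserved, so it is bounded on $\Omega$. Therefore

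$$\Big|\sum_{i<j}\gamma_i\gamma_j\log_+\frac1{r_{ij}}\Big|\le C.$$

If the closest pair has equal signs, we are done. Otherwise it contributes at most $-c\log R$ to this sum. Some positive term must then be at least $c'\log R$, which gives the required pair. ∎

**Unbounded orbits.** Split $\Omega_R$ into the regions $r>R^{-1/2}$, $R^{-1-\sigma}<r\le R^{-1/2}$, and $r\le R^{-1-\sigma}$. On the first use the bound for $|\Omega_R|$. On the second use Lemma 9 and the equal-sign bound of Lemma 8. On the third sum the general bound of Lemma 8 over dyadic $\varepsilon$. For large $R$ this gives

$$\int_{\Omega_R}\frac{dz}r\le C(\log R)^N\big(R^{1/2}+R^{1+\sigma}R^{-2\sigma}+R^2R^{-1-\sigma}\big)\le CR^{1-\sigma}(\log R)^N.$$

Suppose an orbit with $T^+\le T$ is unbounded. It stays in $\Omega_R$ until $\max|z_i|$ first equals $R$. Since $|\dot z_i|\le C/r$,

$$R-R_0\le C\int_0^{T^+}\frac{\mathbf 1_{\Omega_R}(z(t))}{r(t)}\,dt.$$

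By (3), the initial data of such orbits have measure at most $CR^{-\sigma}(\log R)^N$ for every large $R$. They therefore form a null set.

**Bounded orbits.** Here we argue as in [MP2, GR]. The interaction of $i$ and $j$ with each other does not change their distance, so

$$\Big|\frac d{dt}\log r_{ij}\Big|\le\frac C{r_{ij}}\sum_{l\ne i,j}\Big(\frac1{r_{il}}+\frac1{r_{jl}}\Big),$$

where $l$ runs over $1,\dots,N$. The right side is locally integrable on $\mathbb C^N$. Apply (3) to its restrictions to balls of integer radius. Along almost every bounded orbit with $T^+\le T$, all distances then stay bounded below, so the solution extends past $T^+$. These orbits also form a null set, and Theorem 2 is proved. ∎
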